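\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{citedthm}[equation]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\s}{\mathfrak s}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\SpinC}{\mathrm{spin}^c}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\PD}{PD}

\begin{document}
\title[Branched double covers and triangulation complexity]
{Floer homology of branched double covers and the triangulation
complexity of alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

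\begin{abstract}
The triangulation complexity of a three-manifold is the least number of
tetrahedra from which it can be built. We show that for a non-split
alternating link with crossing number $c>0$, the complexity of the
complement lies between $c/27$ and $4c$, and the complexity of the
branched double cover lies between $c/9$ and $24c$. The lower bounds
come from comparing two estimates. The Heegaard Floer correction terms
of a rational homology sphere built from $t$ tetrahedra lie in an
interval of length $3t/2$, while those of the branched double cover of
an alternating link spread over an interval of length at least $c/6$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is what the Heegaard Floer homology of the
branched double cover $\Sigma(L)$ of a link $L\subset S^3$ says about
the size of $L$. Ozsv\'ath and Szab\'o~\cite{OS05} related this homology
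to Khovanov homology by a spectral sequence, and Lipshitz, Ozsv\'ath and
Thurston~\cite{LOT} showed how to compute that spectral sequence from a
diagram, one crossing at a time. For a non-split alternating link the
spectral sequence collapses, and the Floer homology has one generator in
each $\SpinC$ structure $\s$. What remains is the grading
$d(\Sigma(L),\s)$ of that generator, the \emph{correction term}. We will
see that these gradings control the size of every triangulation of
$\Sigma(L)$, and of every triangulation of $S^3\setminus L$.

Write $\Delta(M)$ for the least number of tetrahedra in a triangulation
of a closed manifold $M$, or in an ideal triangulation of a link
complement $M$. (Conventions are in Section~\ref{sec:triangulations}.)
Upper bounds on $\Delta$ are easy to give. Lower bounds of the right
order are known for few classes of manifolds. One is the class of lens
spaces, which are the branched double covers of two-bridge links:

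\begin{citedthm}[Lackenby--Purcell~\cite{LP-elliptic}]\label{thm:LP}
There is a constant $k>0$ such that $\Delta(L(p,q))\geq k\sum_i a_i$
whenever $p/q>1$ has continued fraction expansion $[a_0,\dots,a_m]$ with
positive entries.
\end{citedthm}

The sum $\sum_i a_i$ is the crossing number of the two-bridge link. For
a general alternating link, hyperbolic volume gives a lower bound which
is linear in the number of twist regions~\cite{Lackenby}, and the order
of the first homology of the cover gives one which is linear in the
logarithm of the determinant~\cite{MP}. Both quantities can be far
smaller than the crossing number $c(L)$. Our main results say that the
crossing number itself is the right measure.

\begin{theorem}\label{thm:complement}
Let $L\subset S^3$ be a non-split alternating link other than the
unknot. Then
\[
\frac{c(L)}{27}\leq \Delta(S^3\setminus L)\leq 4\,c(L).
\]
If $L$ is a knot, then $27$ can be replaced by $18$.
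\end{theorem}

\begin{theorem}\label{thm:cover}
Let $L\subset S^3$ be a non-split alternating link other than the
unknot. Then
\[
\frac{c(L)}{9}\leq \Delta(\Sigma(L))\leq 24\,c(L).
\]
In particular, Theorem~\ref{thm:LP} holds with $k=1/9$.
\end{theorem}

The upper bounds are standard. The lower bounds can be read as a
three-dimensional form of Tait's conjecture that reduced alternating
diagrams minimize crossing number: up to a universal factor, no
triangulation describes an alternating link more economically than its
alternating diagram does. Some hypothesis on the link is needed. The
complement of the torus knot whose parameters are the $n^{\text{th}}$
and $(n+1)^{\text{st}}$ Fibonacci numbers can be built from $O(n)$
tetrahedra, using layered solid tori, but the crossing number of this
knot is exponential in $n$.

Both theorems follow from an inequality valid for all rational homology
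spheres.

\begin{theorem}\label{thm:general}
Let $Y$ be a rational homology sphere and $J\subset Y$ a link, possibly
empty. Suppose that $Y\setminus J$ has a triangulation with $t$
tetrahedra. Let $\s$ and $\s'$ be $\SpinC$ structures on $Y$ such that
the class $\PD(\s'-\s)\in H_1(Y)$ has linking number $0\in\QQ/\ZZ$ with
each component of $J$. Then
\[
|d(Y,\s')-d(Y,\s)|\leq \tfrac32\,t.
\]
\end{theorem}
(This is proved in Section~\ref{sec:general-proof}. When $J$ is empty,
there is no condition on $\s$ and $\s'$.)

The argument has four steps:
\begin{enumerate}
\item\label{step:surface} Use the linking form to turn a class
  $a\in H_1(Y)$ into a $\QQ/\ZZ$-valued cocycle on the triangulation.
  Lifting the cocycle to $[-\frac12,\frac12]$ produces a link
  representing $\pm a$, together with a many-sheeted surface bounded by
  that link.
\item\label{step:count} Show that each tetrahedron contributes at most
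  $\frac12$ to $-\chi$ per sheet, and then join the components of the
  link by bands.
\item\label{step:NiWu} Apply the rational genus bound of Ni and
  Wu~\cite{NW-genus} to the resulting knot.
\item\label{step:spread} Exhibit two $\SpinC$ structures on $\Sigma(L)$
  whose correction terms differ by at least $c(L)/6$.
\end{enumerate}

The main point is in Steps~\eqref{step:surface} and~\eqref{step:count}.
The order of $a$, and with it the number of sheets, may be exponentially
large in $t$. The estimate of Ni and Wu depends only on the Euler
characteristic per sheet, and we bound this independently of the order.
Step~\eqref{step:spread} is a short computation with colorings of the
two Tait graphs.

\subsection{Organization}
Section~\ref{sec:prelim} fixes conventions and states the results from
Heegaard Floer theory that we use. Section~\ref{sec:surfaces} carries
out Steps~\eqref{step:surface}--\eqref{step:NiWu}, proving
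Theorem~\ref{thm:general}. Section~\ref{sec:alternating} carries out
Step~\eqref{step:spread}. In Section~\ref{sec:complexity} we deduce
Theorems~\ref{thm:complement} and~\ref{thm:cover}, and give applications
to homology cobordism, ribbon concordance and Dehn surgery.

\subsection{Further remarks}
The closest earlier work concerns homology classes of order two. Jaco,
Rubinstein and Tillmann~\cite{JRT-lens,JRT-norm} bound complexity from
below using the normal surface dual to a $\ZZ/2$-valued cocycle, and so
obtain exact values for some infinite families. Ni and
Wu~\cite{NW-triang} combine these bounds with correction terms. The idea
of passing from a triangulation to a surface, and from there to
correction terms, is theirs. Our construction extends it to classes of
any order. This is essential for knots, whose branched double covers
have homology of odd order. The minimal genus problem for a torsion
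homology class was posed by Turaev~\cite{Turaev}. Rounding a
circle-valued cochain and recording the resulting vortices is a familiar
device in lattice gauge theory.

There are two other approaches to linear lower bounds. Cha~\cite{Cha}
uses Cheeger--Gromov invariants, and treats for instance the lens spaces
$L(n,1)$. Lackenby and Purcell~\cite{LP-fibred,LP-elliptic} use the
geometry of mapping class groups to treat fibered hyperbolic manifolds,
with constants depending on the genus of the fiber, as well as elliptic
and Sol manifolds. The constants in Theorems~\ref{thm:complement}
and~\ref{thm:cover} do not depend on the bridge number or on any genus.

We do not determine $\Delta$ exactly. In particular, the conjectured
formula $\Delta(L(p,q))=\sum_i a_i-3$ for $p>3$ (see~\cite{JRT-lens}) is
not proved here. Also, Theorem~\ref{thm:general} says nothing about
integer homology spheres.

\section{Preliminaries}\label{sec:prelim}

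In this section we fix notation for triangulations and surfaces, and
then quote two theorems about correction terms. Homology has integer
coefficients unless others are indicated.

\subsection{Triangulations}\label{sec:triangulations}
Let $Y$ be a closed, connected, oriented three-manifold and $J\subset Y$
a link, possibly empty. Let $Y/J$ be the space obtained by collapsing
each component of $J$ to its own point.

\begin{definition}
A \emph{triangulation of $Y\setminus J$} is a finite collection $\cT$ of
tetrahedra with their faces glued in pairs, together with a
homeomorphism from the resulting space to $Y/J$. The least number of
tetrahedra in such a triangulation is denoted $\Delta(Y\setminus J)$.
\end{definition}

The collapsed components of $J$ are the ideal vertices of $\cT$. We
allow other vertices as well, and we allow two faces of one tetrahedron
to be glued together. So our lower bounds apply in particular to
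simplicial triangulations, to one-vertex triangulations, and to ideal
triangulations with no finite vertices.

The space $Y/J$ is homotopy equivalent to $Y$ with a disk attached along
each component $J_i$ of $J$. Hence
\begin{equation}\label{eq:H1-quotient}
H_1(Y/J)=H_1(Y)/\langle [J_i]\rangle.
\end{equation}

\subsection{Surfaces with several sheets}
\begin{definition}
Let $\Lambda\subset Y$ be an oriented link and $n\geq1$. An
\emph{$n$-sheeted surface} for $\Lambda$ is a compact oriented surface
$F$, with a map to $Y$ which embeds the interior of $F$ in
$Y\setminus\Lambda$ and sends $\partial F$ to $\Lambda$. We require
that, near each point of $\Lambda$, the image consist of $n$ half-planes
meeting along $\Lambda$, each inducing the given orientation of
$\Lambda$.
\end{definition}

If $\Lambda$ is a knot and $F$ has no closed components, then the part
of $F$ outside a tubular neighborhood of $\Lambda$ is a rational Seifert
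surface, whose boundary meets the meridian $n$ times. If $Y$ is a
rational homology sphere and $\gamma$ is a loop in $Y\setminus\Lambda$,
then
\begin{equation}\label{eq:linking}
\lk([\Lambda],[\gamma])=\tfrac1n\,F\cdot\gamma\in\QQ/\ZZ.
\end{equation}
Here $\lk$ is the linking form, which is nonsingular. Its overall sign
plays no role.

\subsection{Correction terms}
For a rational homology sphere $Y$, the correction terms
$d(Y,\s)\in\QQ$ were defined in~\cite{OS03}. They are invariant under
$\SpinC$ rational homology cobordism, and change sign when the
orientation of $Y$ is reversed.

\begin{citedthm}[{\cite[Theorem 1.1]{NW-genus}}]\label{thm:NW}
Let $K$ be an oriented knot in a rational homology sphere $Y$, and let
$F$ be an $n$-sheeted surface for $K$ with no closed components. Then,
for every $\SpinC$ structure $\s$,
\[
d(Y,\s+\PD[K])-d(Y,\s)\leq 1-\frac{\chi(F)}{n}.
\]
\end{citedthm}

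(The statement for disconnected $F$ follows from the statement for
connected $F$, because $\chi(F)/n$ is a weighted average of the
corresponding ratios for the components.)

Now let $D$ be a connected alternating diagram of a link $L$, and let
$G$ be one of its Tait graphs. The edge set $E$ of $G$ is the set of
crossings of $D$. Orient the edges arbitrarily, give $\ZZ^E$ the
standard inner product, and let $\cF=H_1(G)\subset\ZZ^E$ be the lattice
of integer flows. A vector $\xi$ in the dual lattice
$\cF^*\subset\cF\otimes\RR$ is \emph{characteristic} if
$\langle\xi,v\rangle\equiv|v|^2\pmod 2$ for all $v\in\cF$.

\begin{citedthm}[{\cite[Theorem 3.4]{OS05}; see
also~\cite{Greene-lattices}}]\label{thm:OS}
The manifold $\Sigma(L)$ is a rational homology sphere, and
$H^2(\Sigma(L))\cong\cF^*/\cF$. The $\SpinC$ structures on $\Sigma(L)$
correspond to the classes $[\xi]$ of characteristic vectors modulo
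$2\cF$, with $x\in\cF^*$ acting by $[\xi]\mapsto[\xi+2x]$. For one of
the two orientations of $\Sigma(L)$,
\[
d(\Sigma(L),[\xi])=\frac14\Bigl(\operatorname{rank}\cF
-\min_{v\in\cF}|\xi+2v|^2\Bigr).
\]
\end{citedthm}

\section{Rational Seifert surfaces in triangulated manifolds}
\label{sec:surfaces}

The goal of this section is the following topological statement, from
which Theorem~\ref{thm:general} is immediate.

\begin{proposition}\label{prop:surface}
Let $Y$ be a rational homology sphere, $J\subset Y$ a link, and $\cT$ a
triangulation of $Y\setminus J$ with $t$ tetrahedra. Let $a\in H_1(Y)$
be a nonzero class with $\lk(a,[J_i])=0$ for every component $J_i$ of
$J$. Then there are an oriented knot $K$ representing $a$, an integer
$n\geq 1$, and an $n$-sheeted surface $F$ for $K$ with no closed
components, such that
\[
1-\frac{\chi(F)}{n}\leq\frac32\,t.
\]
\end{proposition}

Section~\ref{sec:ball} describes a local model, and uses it to pass from
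links to knots. We then build a link and a surface, first on the
$2$-skeleton of $\cT$ (Section~\ref{sec:skeleton}) and then inside the
tetrahedra (Section~\ref{sec:tetrahedra}). The estimate is completed in
Section~\ref{sec:general-proof}.

\subsection{Two fillings of a ball}\label{sec:ball}
Mark four points $P_1,N_1,P_2,N_2$, in this order, on the equator of a
ball $B$. Fix $0\leq r\leq n$. On $\partial B$, draw $r$ parallel arcs
along each of the segments $P_1N_1$ and $P_2N_2$ of the equator, and
$n-r$ parallel arcs along each of the other two segments. The arcs are
disjoint except at their endpoints, and are oriented from the $P_i$ to
the $N_j$. So $n$ arcs end at each marked point.

The chords $N_1P_1$ and $N_2P_2$ cut the equatorial disk into two bigons
and a quadrilateral. Take $r$ copies of each bigon and $n-r$ copies of
the quadrilateral. Push the copies off one another vertically, keeping
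the chords fixed, so that they meet $\partial B$ in the given arcs. This
gives $n+r$ disks. Exactly $n$ of them meet along each chord, and each
of these orients the chord from $N_i$ to $P_i$.

We call this the \emph{first filling} of $B$. The \emph{second filling}
is defined in the same way, using the chords $N_1P_2$ and $N_2P_1$. It
consists of $2n-r$ disks.

Suppose that the chords of one filling lie on different components of an
oriented link. Changing to the other filling then merges these two
components, and does not change the homology class of the link.

\begin{lemma}\label{lem:bands}
Let $\Lambda\subset Y$ be an oriented link with $\ell\geq1$ components,
and let $F$ be an $n$-sheeted surface for $\Lambda$ with no closed
components. Then some knot homologous to $\Lambda$ has an $n$-sheeted
surface $F'$ with no closed components and with
$\chi(F')=\chi(F)-n(\ell-1)$.
\end{lemma}

\begin{proof}
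By induction, it suffices to reduce $\ell$ by one when $\ell\geq2$.

Call the components of the complement of the image of $F$
\emph{regions}. We claim that some region is adjacent to two components
of $\Lambda$. Each side of each component of $F$ lies in a single
region. Since $F$ has no closed components, it follows that every region
is adjacent to at least one component of $\Lambda$. Suppose that each
region is adjacent to exactly one, and label the region by that
component. The regions on the two sides of a component of $F$ then have
the same label, as do all the regions around a component of $\Lambda$.
So the labels extend to a locally constant function on $Y$. This
function takes $\ell\geq 2$ values, which is impossible as $Y$ is
connected.

Choose an arc in a region joining two different components of $\Lambda$.
Let $B$ be the union of two small balls, centered at the ends of the
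arc, and a thin tube around the arc. Each small ball meets $\Lambda$ in
a diameter and meets $F$ in $n$ half-disks. So $F\cap B$ is the first
filling of the model above, with $r=n$. Replace it with the second
filling. This merges the two components of $\Lambda$. It replaces $2n$
disks by $n$ disks, attached along the same arcs in $\partial B$, so it
lowers $\chi$ by $n$. Every new disk has boundary on the link, so no
closed component is created.
\end{proof}

\subsection{The surface on the $2$-skeleton}\label{sec:skeleton}
Let $Y$, $J$, $\cT$ and $a$ be as in Proposition~\ref{prop:surface}. By
Equation~\eqref{eq:H1-quotient}, the character $\lk(a,\cdot)$ factors
through $H_1(Y/J)$. It is therefore represented by a cellular
$1$-cocycle on $\cT$ with values in $\QQ/\ZZ$. Lift this cocycle to a
rational cochain $w$ satisfying
\[
|w(e)|\leq\tfrac12\qquad\text{for every edge }e.
\]
Choose an even integer $n$ such that $nw$ is integral.

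The coboundary $\delta w$ is integral, and has absolute value at most
$\frac32$ on each triangle. So it takes values in $\{-1,0,1\}$. Call a
triangle a \emph{vortex} if $\delta w\neq0$ on it.

Mark $n|w(e)|$ points on each edge $e$, and coorient them in the
direction in which $w$ is positive. In each triangle, draw disjoint
cooriented arcs ending at the marked points, as follows:
\begin{itemize}
\item Suppose that the triangle is not a vortex. Then one side carries
  as many points as the other two together, and has the opposite
  coorientation around the boundary. Join the points on this side to the
  points on the other two sides.
\item Suppose that the triangle is a vortex. Orient it so that the three
  values of $w$ along its boundary add up to $1$. Each value is at most
  $\frac12$, so each is non-negative. Thus there are exactly $n$ marked
  points on the boundary, all cooriented in the same direction around
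  it. Join each of them to the center of the triangle.
\end{itemize}
We call all of these arcs \emph{segments}.

\subsection{The surface in the tetrahedra}\label{sec:tetrahedra}
Let $\sigma$ be a tetrahedron of $\cT$, considered before any
identifications are made. Orient its faces as its boundary. Since
$\delta\delta w=0$, the number of faces with $\delta w=1$ equals the
number with $\delta w=-1$. Call this number $k\in\{0,1,2\}$.

On the sphere $\partial\sigma$, the segments join up to form closed
curves, together with paths between the centers of vortices. The
coorientation orients these curves and paths. We choose the convention
so that all $n$ segments point away from the center of a face with
$\delta w=1$, and toward the center of a face with $\delta w=-1$.

We will fill in $\sigma$ with $k$ arcs, called \emph{strands}, and with
some oriented disks. Each strand runs from the center of a face with
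$\delta w=-1$ to the center of a face with $\delta w=1$. The boundary of
each disk consists of segments and strands. Each segment in
$\partial\sigma$ lies on one disk, and $n$ disks meet along each strand.
Define the \emph{weight} of a disk to be $\frac m2-1$, where $m$ is the
number of segments in its boundary.

\begin{lemma}\label{lem:weight}
There is such a filling of $\sigma$ in which every disk has non-negative
weight and the total weight is at most $n/2$. When $k=2$ there are two
such fillings, related as in Section~\ref{sec:ball}.
\end{lemma}

\begin{proof}
Number the vertices of $\sigma$ from $0$ to $3$, and write $w_{ij}$ for
the value of $w$ on the edge from $i$ to $j$.

\smallskip
\textbf{The case $k=0$.} Here $w_{ij}=h_j-h_i$ for some heights
$h_i\in\frac1n\ZZ$. The heights lie in an interval of length at most
$\frac12$. Extend $h$ to an affine function on $\sigma$. Up to isotopy,
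the curves on $\partial\sigma$ are the boundaries of the level sets of
$h$ at the odd multiples of $\frac1{2n}$. Fill with these level sets.
There are at most $n/2$ of them. Each is a triangle, of weight
$\frac12$, or a quadrilateral, of weight $1$.

\smallskip
\textbf{The case $k=1$.} Suppose that the vortices are the faces $012$
and $013$. They have opposite signs, and they induce opposite
orientations on their common edge. So, after exchanging the vertices $0$
and $1$ if necessary,
\[
w_{01}+w_{12}+w_{20}=1=w_{01}+w_{13}+w_{30},
\]
and all five of these values lie in $[0,\frac12]$. It follows that
$w_{12}$ and $w_{13}$ lie in $[\frac12-w_{01},\frac12]$. The face $123$
is not a vortex, so $|w_{23}|=|w_{13}-w_{12}|\leq w_{01}$. Therefore
\begin{equation}\label{eq:edge-sum}
\sum_{i<j}|w_{ij}|=2-w_{01}+|w_{23}|\leq2.
\end{equation}

There are no closed curves on $\partial\sigma$. Indeed, a closed curve
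would avoid the two vortices, so it could cross only the edge $23$,
whereas a segment in a non-vortex face joins two different edges. Thus
we have $n$ parallel paths joining the centers of the two vortices. Fill
with one unknotted strand and $n$ disks, each bounded by the strand and
one path.

A path crossing $j\geq1$ edges has $j+1$ segments, so the corresponding
disk has weight $(j-1)/2\geq0$. By Equation~\eqref{eq:edge-sum}, the
paths cross edges at most $2n$ times in all. So the total weight is at
most $(2n-n)/2=n/2$.

\smallskip
\textbf{The case $k=2$.} Two vortices of the same sign induce opposite
orientations on their common edge, so $w$ is both non-negative and
non-positive on that edge. Hence $w$ vanishes on a pair of opposite
edges, and $|w|=\frac12$ on the other four. Each face with $\delta w=1$
is then joined to each face with $\delta w=-1$ by $n/2$ parallel paths,
and each path has two segments. This is the configuration of
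Section~\ref{sec:ball}, with $r=n/2$. Either filling has $n$ disks of
weight $0$ and $n/2$ disks of weight $1$.
\end{proof}

\subsection{The genus bound}\label{sec:general-proof}

\begin{proof}[Proof of Proposition~\ref{prop:surface}]
Fill each tetrahedron as in Lemma~\ref{lem:weight}. A vortex has
opposite signs as seen from its two sides, so the strands join up to
form an oriented link $\Lambda$. The disks join up to form an
$n$-sheeted surface $F_0$ for $\Lambda$. Both $\Lambda$ and $F_0$ avoid
the vertices of $\cT$, so they lie in $Y\setminus J\subset Y$.

Modulo $n$, the surface $F_0$ is a cycle, and it meets each edge $e$
algebraically $nw(e)$ times. So, by Equation~\eqref{eq:linking}, the
characters $\lk([\Lambda],\cdot)$ and $\lk(a,\cdot)$ agree up to a sign.
Since the linking form is nonsingular, $[\Lambda]=\pm a$. After
reversing the orientations of $\Lambda$ and $F_0$ if necessary, we have
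$[\Lambda]=a$. In particular, $\Lambda$ is not empty.

Choose the fillings of the tetrahedra with $k=2$ so as to minimize the
number $\ell$ of components of $\Lambda$. The two strands in any such
tetrahedron then lie on the same component, since otherwise changing the
filling would lower $\ell$. So each tetrahedron contains strands of at
most one component, and
\begin{equation}\label{eq:components}
\ell\leq t.
\end{equation}

Let $F_1$ be the result of discarding the closed components of $F_0$.
The disks give $F_1$ a cell structure. The vertices and edges on
$\partial F_1$ contribute $0$ to the Euler characteristic. The interior
edges are the segments, and each of these occurs twice in the boundaries
of the disks. Hence
\[
-\chi(F_1)=\sum_{\text{disks in }F_1}\Bigl(\frac m2-1\Bigr)
-\#\{\text{interior vertices of }F_1\}.
\]
Since all weights are non-negative, the right side is at most the total
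weight of the disks in $F_0$. By Lemma~\ref{lem:weight},
\begin{equation}\label{eq:chi}
-\chi(F_1)\leq \frac{nt}2.
\end{equation}

Lemma~\ref{lem:bands} now gives a knot $K$ representing $a$, and an
$n$-sheeted surface $F$ for $K$ with no closed components. By
Equations~\eqref{eq:components} and~\eqref{eq:chi},
\[
1-\frac{\chi(F)}n=1-\frac{\chi(F_1)}n+(\ell-1)\leq\frac t2+t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $\s\neq\s'$, and that $d(Y,\s')\geq d(Y,\s)$. Apply
Proposition~\ref{prop:surface} to $a=\PD(\s'-\s)$, and then apply
Theorem~\ref{thm:NW} to the resulting knot and surface.
\end{proof}

\section{The correction terms of an alternating link}
\label{sec:alternating}

Next we show that the correction terms of $\Sigma(L)$ are widely spread.
For the application to link complements, the two $\SpinC$ structures
must differ by an element of a prescribed subgroup, so we include this
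in the statement.

\begin{proposition}\label{prop:spread}
Let $L$ have a connected, reduced alternating diagram with $c>0$
crossings. Let $A\subset H^2(\Sigma(L))$ be a subgroup with quotient
$(\ZZ/2)^k$, where $k\geq0$. Then there are $\SpinC$ structures $\s$ and
$\s'$ with $\s'-\s\in A$ and
\[
|d(\Sigma(L),\s')-d(\Sigma(L),\s)|\geq\frac c6-\frac{3k}2.
\]
\end{proposition}

We use the notation and the orientation of Theorem~\ref{thm:OS}. Let
$\pi\colon\RR^E\to\cF\otimes\RR$ be the orthogonal projection. For a
sign vector $\epsilon\in\{\pm1\}^E$, the vector $\pi\epsilon$ is
characteristic. Let $\s_\epsilon$ be the corresponding $\SpinC$
structure. The following observation is standard;
compare~\cite{Greene-lattices}.

\begin{lemma}\label{lem:signs}
We have $d(\Sigma(L),\s_\epsilon)=
\frac14(\operatorname{rank}\cF-|\pi\epsilon|^2)$.
\end{lemma}

\begin{proof}
For $v\in\cF$, all the entries of $\epsilon+2v$ are odd. So
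\[
|\pi\epsilon+2v|^2-|\pi\epsilon|^2=|\epsilon+2v|^2-|\epsilon|^2\geq0,
\]
and the minimum in Theorem~\ref{thm:OS} is attained at $v=0$.
\end{proof}

So we need one sign vector which is close to the space of flows, and
another which is close to its orthogonal complement.

\begin{lemma}\label{lem:colorings}
There are vectors $u\in\cF^\perp$ and $v\in\cF$, with all entries in
$\{\pm1,\pm2,\pm3\}$, such that
\[
\sum_{e\in E}\Bigl(1-\frac{|u_e|}2\Bigr)^2\leq\frac c6
\qquad\text{and}\qquad
\sum_{e\in E}\Bigl(1-\frac{|v_e|}2\Bigr)^2\leq\frac c6.
\]
\end{lemma}

\begin{proof}
The diagram is reduced, so neither $G$ nor its planar dual has a loop.
By the four color theorem~\cite{RSST}, the vertices of $G$ can be
properly colored with four colors. Identify the colors with
$\{0,1,2,3\}$ by a uniformly random bijection, and let $u$ be the
coboundary of the resulting function on the vertices. Then $u$ is
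orthogonal to $\cF$.

The values at the two ends of an edge $e$ form a uniformly random pair.
So $|u_e|=2$ with probability $\frac13$, and otherwise $|u_e|$ is $1$ or
$3$. Thus the expected value of $(1-|u_e|/2)^2$ is
$\frac23\cdot\frac14=\frac16$, and some bijection gives the first
inequality.

A coboundary in the dual graph is a flow in $G$. So the same argument,
applied to the dual graph, gives $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Let $u$ and $v$ be as in Lemma~\ref{lem:colorings}, and let $\epsilon$
be the vector of signs of the entries of $v$. Since $v/2$ lies in the
image of $\pi$,
\begin{equation}\label{eq:long}
|\pi\epsilon|^2=c-|\epsilon-\pi\epsilon|^2
\geq c-|\epsilon-v/2|^2\geq\frac{5c}6.
\end{equation}

Let $\epsilon''$ be the vector of signs of the entries of $u$. The
sublattice $\cF\subset\ZZ^E$ is primitive, so the projections $\pi e$ of
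the basis vectors generate $\cF^*$. Hence there are $k$ edges whose
classes form a basis for $H^2(\Sigma(L))/A$. Changing the sign of
$\epsilon''$ at $e$ changes $\s_{\epsilon''}$ by $\pm[\pi e]$. So, by
changing at most $k$ signs, we obtain a sign vector $\epsilon'$ with
$\s_{\epsilon'}-\s_\epsilon\in A$.

Changing the sign at $e$ increases the squared distance to $u/2$ by
\[
(1+|u_e|/2)^2-(1-|u_e|/2)^2=2|u_e|\leq6.
\]
Since $\pi u=0$, it follows that
\begin{equation}\label{eq:short}
|\pi\epsilon'|^2\leq|\epsilon'-u/2|^2\leq\frac c6+6k.
\end{equation}
By Lemma~\ref{lem:signs} and Equations~\eqref{eq:long}
and~\eqref{eq:short},
\[
d(\Sigma(L),\s_{\epsilon'})-d(\Sigma(L),\s_\epsilon)
\geq\frac14\Bigl(\frac{2c}3-6k\Bigr)=\frac c6-\frac{3k}2.\qedhere
\]
\end{proof}

\begin{remark}
The four color theorem affects only the constants. With five colors, and
with the test vectors $\frac25u$ and $\frac25v$, the same argument gives
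$3c/20$ in place of $c/6$ when $k=0$.
\end{remark}

\section{Triangulation complexity}\label{sec:complexity}

In this section we combine Theorem~\ref{thm:general} with
Proposition~\ref{prop:spread}. Let $L$ be a non-split alternating link
other than the unknot. It has a connected, reduced alternating diagram
$D$. By the theorem of Kauffman, Murasugi and Thistlethwaite (see,
e.g.,~\cite{Lickorish}), the number of crossings of $D$ is $c=c(L)$.

\subsection{Branched double covers}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Proposition~\ref{prop:spread}, with $k=0$, gives two correction terms
differing by at least $c/6$. Theorem~\ref{thm:general}, with
$J=\emptyset$, then gives $c/6\leq\frac32\Delta(\Sigma(L))$. This is the
lower bound.

For the upper bound, consider the union of the two checkerboard surfaces
of $D$. This is the $2$-skeleton of a cell structure on $S^3$ with two
$3$-cells. Its $1$-skeleton consists of $L$ and a vertical arc at each
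crossing. Each of the $c+2$ regions of $D$ gives a $2$-cell, and a
region with $j\geq2$ corners gives a $2j$-gon, which we cut into $2j-2$
triangles. There are $4c$ corners in all, so there are $6c-4$ triangles.
Coning off each of the two $3$-cells gives a triangulation of $S^3$ with
$12c-8$ tetrahedra, which contains $L$ in its $1$-skeleton. This lifts
to a triangulation of $\Sigma(L)$ with $24c-16$ tetrahedra.

Finally, suppose that $p/q=[a_0,\dots,a_m]>1$. Then $L(p,q)$ is the
branched double cover of a two-bridge link which has a reduced
alternating diagram with $\sum_i a_i$ crossings.
\end{proof}

\subsection{Link complements}
A triangulation of $S^3\setminus L$ gives no preferred description of
the meridians, so it does not directly give a triangulation of
$\Sigma(L)$ of comparable size. This is why we allowed the link $J$ in
Theorem~\ref{thm:general}.

\begin{proof}[Proof of Theorem~\ref{thm:complement}]
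The upper bound comes from the usual decomposition of the complement
into four tetrahedra per crossing, with two finite vertices;
see~\cite{Weeks}.

For the lower bound, suppose that $L$ has $l$ components, and that
$S^3\setminus L$ has a triangulation with $t$ tetrahedra. Let
$Y=\Sigma(L)$, and let $J\subset Y$ be the preimage of $L$. The
triangulation lifts to a triangulation of $Y\setminus J$ with $2t$
tetrahedra.

By a transfer argument, the covering involution acts on $H_1(Y)$ by
$-1$. It fixes each component $J_i$ pointwise, so $2[J_i]=0$. Let
\[
A=\{x\in H^2(Y)\mid \lk(\PD x,[J_i])=0\text{ for all }i\}.
\]
Then $H^2(Y)/A\cong(\ZZ/2)^k$ for some $k$. Since $H_1(Y;\ZZ/2)$ has
dimension $l-1$, we have $k\leq l-1$. Theorem~\ref{thm:general} applies
to the two $\SpinC$ structures from Proposition~\ref{prop:spread}, and
gives
\[
\frac c6-\frac{3(l-1)}2\leq\frac32\cdot2t.
\]
That is,
\begin{equation}\label{eq:final}
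c\leq18\,t+9(l-1).
\end{equation}
This proves the statement for knots.

In general, the dual graph of the triangulation has $t$ vertices and
$2t$ edges, and its fundamental group surjects onto
$\pi_1(S^3\setminus L)$. So $l=b_1(S^3\setminus L)\leq t+1$, and
Equation~\eqref{eq:final} gives $c\leq27\,t$.
\end{proof}

\begin{remark}
Suppose that the curves of a Heegaard diagram for $\Sigma(L)$ cut the
surface into disks. Then the union of the surface and the compressing
disks is dual to a triangulation with one tetrahedron for each
intersection point. So the diagram has at least $c(L)/9$ intersection
points. Greene's diagram~\cite{Greene-tree}, which underlies the
computation in~\cite{LOT}, has a bounded number of intersection points
per crossing.
\end{remark}

\subsection{Cobordism, concordance and surgery}
The lower bounds use only the correction terms, so they pass to other
manifolds and knots. We give three instances.

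\begin{corollary}
Let $L$ be a non-split alternating link. Every three-manifold $Y$ which
is smoothly integer homology cobordant to $\Sigma(L)$ satisfies
$\Delta(Y)\geq c(L)/9$.
\end{corollary}

\begin{proof}
The manifolds $Y$ and $\Sigma(L)$ have the same correction terms. Apply
Proposition~\ref{prop:spread} and Theorem~\ref{thm:general}.
\end{proof}

\begin{corollary}
Let $K$ be an alternating knot. Suppose that there is a concordance from
$K$ to a knot $K'$ built from births and saddles only. Then
$\Delta(S^3\setminus K')\geq c(K)/18$.
\end{corollary}

\begin{proof}
The branched double cover $W$ of the concordance is a rational homology
cobordism, built from $\Sigma(K)$ by attaching one-handles and
two-handles. So $H_3(W,\Sigma(K))=0$, while $H_2(W,\Sigma(K))$ is free
of rank zero. Hence $H^3(W,\Sigma(K))=0$, and every $\SpinC$ structure
on $\Sigma(K)$ extends over $W$. Every correction term of $\Sigma(K)$ is
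therefore a correction term of $\Sigma(K')$. By
Proposition~\ref{prop:spread}, two correction terms of $\Sigma(K')$
differ by at least $c(K)/6$.

The branch locus in $\Sigma(K')$ is null-homologous. So
Theorem~\ref{thm:general}, applied to the lift of a minimal
triangulation of $S^3\setminus K'$, gives
$c(K)/6\leq3\Delta(S^3\setminus K')$.
\end{proof}

For the last application, recall the surgery formula of Ni and
Wu~\cite[Proposition 1.6]{NW-cosmetic}. It gives an integer
$V_0(K)\geq0$, depending only on the knot $K\subset S^3$, such that for
all $p/q>0$ and all $i\in\ZZ/p$,
\[
0\leq d(L(p,q),i)-d(S^3_{p/q}(K),i)\leq2V_0(K).
\]

\begin{corollary}
For any knot $K\subset S^3$ and any slope $p/q=[a_0,\dots,a_m]>1$,
\[
\Delta(S^3_{p/q}(K))\geq\frac19\sum_i a_i-\frac43V_0(K).
\]
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:spread}, two correction terms of $L(p,q)$
differ by at least $\frac16\sum_i a_i$. The corresponding correction
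terms of $S^3_{p/q}(K)$ differ by at least $\frac16\sum_i a_i-2V_0(K)$.
Now apply Theorem~\ref{thm:general}.
\end{proof}

\end{document}
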